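\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HD}{\mathsf{HD}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\inter}{\operatorname{int}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Sharper bounds on the Hadwiger--Debrunner numbers in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\HD_2(p,q)$ be the number of points needed, in the worst case, to pierce a family of compact convex sets in the plane in which every $p$ members include $q$ with a common point. For fixed $q\ge3$, the best known upper bound has been $p^{\frac{3(q-1)}{2q-4}+o(1)}$, obtained by combining results of Keller, Smorodinsky and Tardos and of Rubin.

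We prove that $\HD_2(p,q)=\tilde O\bigl(p^{\frac{3(q-1)}{2q-3}}\bigr)$. In particular, $\HD_2(p,3)=\tilde O(p^2)$. This matches a recent lower bound of Keller up to a polylogarithmic factor and settles the planar case of her question on its tightness.

The proof also yields planar weak $\eps$-nets of size $\tilde O(\eps^{-3/2})$, which slightly sharpens Rubin's theorem and the known bounds on $\HD_2(p,q)$ for large $q$.
\end{abstract}

\section{Introduction}

\subsection{Background}

A family $\F$ of at least $p$ nonempty sets has the \emph{$(p,q)$-property} if every $p$ of its members include $q$ with a common point. A \emph{transversal} of $\F$ is a set of points meeting all its members, and $\tau(\F)$ is the least size of a transversal. By Helly's theorem, $\tau(\F)=1$ for compact convex sets in $\R^d$ with the $(d+1,d+1)$-property. The following extension was conjectured by Hadwiger and Debrunner~\cite{HD57}.

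\begin{theorem}[Alon and Kleitman \cite{AK}]
Let $p\ge q\ge d+1$. Then $\tau(\F)$ is bounded over all families $\F$ of compact convex sets in $\R^d$ with the $(p,q)$-property.
\end{theorem}

The best possible bound is the \emph{Hadwiger--Debrunner number} $\HD_d(p,q)$. Its upper estimates rest on weak $\eps$-nets. Let $f_d(\eps)$ be the least integer such that, for every finite multiset $P$ in $\R^d$, the convex sets containing at least $\eps|P|$ points of $P$ have a transversal of size $f_d(\eps)$. Keller, Smorodinsky and Tardos~\cite{KST} proved that
\begin{equation}\label{eq:KST}
\HD_d(p,q)\le f_d(\beta)\qquad\text{for some }\beta=\Omega_d\bigl(p^{-\frac{q-1}{q-d}}\bigr).
\end{equation}
With the estimate $f_2(\eps)=O(\eps^{-2})$ of~\cite{ABFK}, this gave $\HD_2(p,q)=O(p^{2(q-1)/(q-2)})$. Rubin~\cite{Rubin22} later showed that $f_2(\eps)=O(\eps^{-3/2-\gamma})$ for every $\gamma>0$, and he also improved the exponent in higher dimensions~\cite{Rubin26}. Substituting his results in \eqref{eq:KST} gives the best upper bounds known for fixed $q$. For instance, $\HD_2(p,3)=O(p^{3+\gamma})$.

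For growing $q$, it was shown in~\cite{KST} that $\HD_2(p,q)\le p-q+2$ when $q\ge p^{1/2+\gamma}$ and $p$ is large. Keller~\cite{KellerExact} recently obtained the exact value $p-q+1$ in the wider range $q\ge p^{1/3+\gamma}$.

Lower bounds have advanced quickly. The exponent for $\HD_2(p,3)$ was raised to $6/5$ by Keller and Smorodinsky~\cite{KS}, to $5/4$ by Roche-Newton~\cite{RN}, and to $3/2$ by Chen, Ge and Shu~\cite{CGS}. The strongest result is the following.

\begin{theorem}[Keller \cite{KellerLower}]\label{thm:lower}
For fixed $q>d\ge2$ we have $\HD_d(p,q)\ge p^{\frac{q-1}{q-d}-o(1)}$. Moreover, $\HD_2(p,3)=\Omega(p^2\log\log p/\log^7p)$.
\end{theorem}

Keller asked whether this is tight. She noted that in the plane a positive answer would follow from $f_2(\eps)=\tilde O(1/\eps)$, which is open.

\subsection{Improved bounds on $\HD_2(p,q)$}

Throughout, logarithms are to base $2$, and $\tilde O$ and $\tilde\Theta$ hide polylogarithmic factors. We make no attempt to optimize these factors.

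\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that for $p\ge q\ge3$,
\[
\HD_2(p,q)\le
\begin{cases}
\mathrm{(a)}\quad O_q\bigl(p^{\frac{3(q-1)}{2q-3}}\log^{c}p\bigr);\\[2pt]
\mathrm{(b)}\quad p-q+O\bigl((p/q)^{3/2}\log^c(2p/q)\bigr)&\text{if }q\ge\log p;\\[2pt]
\mathrm{(c)}\quad p-q+1&\text{if }q\ge p^{1/3}\log^cp\text{ and $p$ is large}.
\end{cases}
\]
\end{theorem}

Part (a) is the main result. It lowers the exponent of $p$ for every fixed $q$:
\[
\begin{array}{l|cccc}
 & q=3&q=4&q=5&q=6\\ \hline
\text{upper bound of \cite{KST}}&4&3&8/3&5/2\\
\text{\cite{KST} combined with \cite{Rubin22}}&3&9/4&2&15/8\\
\text{Theorem~\ref{thm:main}(a)}&2&9/5&12/7&5/3\\
\text{lower bound of \cite{KellerLower}}&2&3/2&4/3&5/4
\end{array}
\]
Together with Theorem~\ref{thm:lower}, it determines the growth rate in the basic case $q=3$.

\begin{corollary}
$\HD_2(p,3)=\tilde\Theta(p^2)$.
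\end{corollary}

Parts (b) and (c) are smaller gains, in which a factor with an arbitrarily small exponent becomes polylogarithmic. They follow by known reductions from a by-product of our argument.

\begin{theorem}\label{thm:nets}
$f_2(\eps)=O\bigl(\eps^{-3/2}\log^{27}(2/\eps)\bigr)$.
\end{theorem}

The proof of (a) does not pass through \eqref{eq:KST}. We assume that $\tau(\F)$ is large and find $p$ members no $q$ of which meet. To do so we sample \emph{bundles}, which are subfamilies of sets that look alike. The bundles already reveal the few places where $q$ of their members could meet. We then pick from each bundle a member that avoids the places determined by the other bundles. The geometric input is Lemma~\ref{lem:flags}: a convex set that avoids a net of near-linear size can be described, relative to a given collection of point-line pairs, by polylogarithmically many of its edges.

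Several ingredients have precedents. Linear programming duality enters as in~\cite{AK}, although we apply it to bundles. Counting pairs of points within the classes of a simplicial partition, and sorting points by angle around such a pair, are ideas from Rubin's proof~\cite{Rubin22}. Testing a convex set against a few points in each cell of a hierarchy is in the spirit of~\cite{CEGGSW,MW}. Our grouping of polygons by means of cuttings resembles the containers for half-spaces of~\cite{BKMS}.

\subsection{Organization of the paper}

Section~\ref{sec:approx} develops the approximation of convex sets by bundles. Section~\ref{sec:main} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:nets}. Section~\ref{sec:discussion} describes what remains open.

\section{Approximating Convex Sets}\label{sec:approx}

\subsection{Conventions and tools}

By compactness, it suffices to consider finite families. Call a finite family \emph{regular} if its members are convex polygons without vertical edges, and every subfamily with a common point has a common interior point. A finite family of nonempty compact convex sets can be made regular by replacing each member with a sufficiently close polygon that contains it in its interior. This does not change which subfamilies intersect, so it preserves both $\tau$ and the $(p,q)$-property. From now on $\F$ is regular, and all probability measures have finite support.

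Besides the minimax theorem, we use three classical results.

\begin{theorem}[$\eps$-nets \cite{HW}; see {\cite[Chapter 10]{Mat02}}]\label{thm:epsnet}
Given a probability measure, a family of ranges of VC-dimension $D$, and $0<\eps\le1/2$, some set of $O(\frac D\eps\log\frac1\eps)$ elements meets every range of measure at least $\eps$. The ranges obtained by applying a fixed Boolean formula to $k\ge2$ ranges from a family of bounded VC-dimension have VC-dimension $O(k\log k)$.
\end{theorem}

\begin{theorem}[hierarchical cuttings, Chazelle \cite{Chazelle}]\label{thm:cut}
There is a constant $\lambda>1$ with the following property. Given a triangle $\Delta_0$, finitely many weighted lines of total weight $W$, and $k\ge0$, there are subdivisions $\Xi_0=\{\Delta_0\},\Xi_1,\dots,\Xi_k$ of $\Delta_0$ into closed triangles with disjoint interiors such that:
\begin{enumerate}
\item $|\Xi_j|=O(\lambda^{2j})$;
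\item each triangle of $\Xi_{j+1}$ lies in a triangle of $\Xi_j$, its \emph{parent};
\item the lines meeting the interior of any one triangle of $\Xi_j$ have total weight at most $W\lambda^{-j}$.
\end{enumerate}
\end{theorem}

Weights and degenerate positions reduce to the usual statement by repeating lines, perturbing them, and passing to the limit.

\begin{theorem}[simplicial partitions, Matou\v sek \cite{Mat92}]\label{thm:part}
Let $X$ be a finite planar set in general position and let $3\le k<|X|$. Then $X$ can be split into classes of size between $k$ and $2k$, each lying in the interior of an associated triangle, so that every line meets the interiors of $O(\sqrt{|X|/k})$ of these triangles.
\end{theorem}

\subsection{Frames and tangent flags}

\begin{definition}
A \emph{frame} of $K\in\F$ is a set of edges of $K$ that includes the edges at its leftmost and rightmost vertices. Its \emph{inner polygon} $S$ is the convex hull of these edges. Its \emph{outer polygon} $O$ is the intersection of the half-planes that contain $K$ and are bounded by the lines of these edges.
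\end{definition}

Thus $S\subseteq K\subseteq O$, and the three polygons have the same projection on the $x$-axis. The set $O\setminus S$ is a disjoint union of convex \emph{pockets}, one for each two consecutive frame edges that do not share a vertex. A pocket is a triangle with one side removed, that side being an edge of $S$. It is an \emph{upper} or a \emph{lower} pocket according to whether it lies above or below $S$. Distinct upper pockets project to disjoint open intervals.

A \emph{flag} is a pair $(y,\ell)$ consisting of a point $y$ and a line $\ell$ through it. It is \emph{tangent} to the frame if $y\in O\setminus S$ and $\ell\cap\inter S=\emptyset$. In that case $\ell$ is not vertical. Adding edges to a frame enlarges $S$ and shrinks $O$, so it creates no new tangent flags.

\begin{observation}\label{obs}
Let $y$ be a point of an upper pocket, and let $v$ be the rightmost vertex of $K$.
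\begin{enumerate}
\item[(i)] If $(y,\ell)$ is tangent, then every point of every other upper pocket lies on or below $\ell$.
\item[(ii)] If $y'$ is in an upper pocket further to the right, then the segment $yy'$ lies in $S$ at all abscissae between the two pockets. The segment $yv$ lies in $S$ at all abscissae to the right of the pocket of $y$.
\end{enumerate}
\end{observation}

\begin{proof}
(i) Let $e$ be one of the two frame edges next to the pocket of $y$. The line $\ell$ passes on or above $e$, whereas $y$ is on or below the line of $e$. So beyond $e$, the line $\ell$ stays on or above the line of $e$, and hence on or above $O$.

(ii) The segment lies in $O$, and on or above the chord of $S$ joining its leftmost and rightmost vertices. The upper boundaries of $O$ and $S$ agree along the frame edges. So the segment is on or below the upper boundary of $S$ along these edges and, by linearity, also across every intermediate pocket.
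\end{proof}

\begin{lemma}\label{lem:flags}
For every set $\Phi$ of $n\ge2$ flags there is a set $N$ of $O(n\log^3n)$ points such that every $K\in\F$ disjoint from $N$ has a frame with $O(\log^4n)$ edges to which no flag of $\Phi$ is tangent.
\end{lemma}

\begin{proof}
Put $h=\lceil\log n\rceil+2$. Let $P$ be the set of points of the flags, and let $x_1<x_2<\cdots$ be their distinct abscissae. A point with abscissa $x_i$ has \emph{rank} $i$. A \emph{dyadic interval} is a set $\{a2^b+1,\dots,(a+1)2^b\}$ with integers $a,b\ge0$ and $2^b\le n$. Each rank lies in at most $h$ dyadic intervals, and each interval of ranks is a union of at most $2h$ of them.

\medskip\noindent\textbf{Step 1: The net.}
Take a flag $(y,\ell)\in\Phi$ with $\ell$ non-vertical and $y$ of rank $i$, and a dyadic interval $J\ni i$. List the points $w\in P$ that lie on or below $\ell$ and whose rank is in $J$ and exceeds $i$. Order the list by decreasing slope of $yw$, breaking ties arbitrarily. For every $w$ whose position in the list is a power of two (including $1$), put in $N$ the points of the line $yw$ at the abscissae $x_{i+1},x_{i+2},x_{i+4},\dots$. Do this for all flags and all $J$, and then repeat with the plane turned upside down. Clearly $|N|=O(nh^3)$.

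\medskip\noindent\textbf{Step 2: If $K\cap N=\emptyset$, then in any frame of $K$ fewer than $4h^3$ pockets contain the point of a tangent flag of $\Phi$.}
Suppose not. By symmetry we may assume that there are $2h^3$ such upper pockets. Choose one tangent flag in each. Cover the interval between the smallest and largest chosen ranks by at most $2h$ dyadic intervals contained in it. One of these, $J$, contains $h^2$ chosen ranks. Split these ranks into $h$ consecutive blocks of size $h$.

Consider a block $i_1<\dots<i_h$. There is a $j\le h-2$ with $i_{j+1}-i_j\le i_h-i_{j+1}$, since otherwise $i_h-i_1\ge2^{h-2}\ge n$. Choose $2^b$ with $i_{j+1}-i_j\le2^b<2(i_{j+1}-i_j)$. Then $i_{j+1}\le i_j+2^b<i_h$. Keep the flag of rank $i_j$ from this block, together with the abscissa $x_{i_j+2^b}$.

We obtain tangent flags $(y_1,\ell_1),\dots,(y_h,\ell_h)$, ordered from left to right, and abscissae $\xi_1,\dots,\xi_h$. Here $\xi_a$ is one of the abscissae used for $y_a$ in Step 1, and for $a<h$ it lies between the pockets of $y_a$ and $y_{a+1}$.

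Let $v$ be the rightmost vertex of $K$. All points with rank in $J$ are to the left of $v$. In the list of $(y_a,\ell_a)$ and $J$, let $W_a$ be the initial segment formed by the points on or above the line $y_av$. For $a<h$, let $G_a$ be the final segment of $W_a$ formed by the points on or below the line $y_ay_{a+1}$. We claim that
\begin{equation}\label{eq:chain}
|W_{a+1}|+1\le|G_a|<\tfrac12|W_a|.
\end{equation}

By Observation~\ref{obs}, the point $y_{a+1}$ is on or below $\ell_a$ and above the line $y_av$. So $y_{a+1}\in G_a\setminus W_{a+1}$. Also, $y_a$ is on or below $\ell_{a+1}$. Hence, to the right of $y_{a+1}$, the line $\ell_{a+1}$ is on or below the line $y_ay_{a+1}$, which in turn is on or below $\ell_a$. Between $y_{a+1}$ and $v$, the line $y_{a+1}v$ is above the line $y_av$. These facts give $W_{a+1}\subseteq G_a$, and the first inequality follows.

If $w\in G_a$, then at the abscissa $\xi_a$ the line $y_aw$ lies between the segments $y_av$ and $y_ay_{a+1}$. By Observation~\ref{obs}(ii), it is therefore in $S\subseteq K$ at this abscissa. As $K$ avoids $N$, the position of $w$ is not a power of two. The largest power of two not exceeding $|W_a|$ is greater than $|W_a|/2$, so the second inequality follows.

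Iterating \eqref{eq:chain} gives $|W_1|\ge2^{h-1}>n$, a contradiction.

\medskip\noindent\textbf{Step 3: The frame.}
Start with the edges at the two extreme vertices of $K$. Suppose that a pocket contains the points of $r>0$ tangent flags of $\Phi$. Let $e_0,\dots,e_{k+1}$ be the consecutive edges of $K$ from the frame edge on one side of this pocket to the frame edge on the other.

Adding $e_i$ to the frame would leave a pocket between $e_0$ and $e_i$ and a pocket between $e_i$ and $e_{k+1}$, either of which may be empty. Let $L_i$ and $R_i$ count those of the $r$ flags whose points lie in these two pockets. Then $L_0=0$, $L_{k+1}=r$ and $L_i+R_i\le r$. For the largest $i$ with $L_i\le r/2$ we have $R_{i+1}<r/2$. Add both $e_i$ and $e_{i+1}$. They are adjacent, so each resulting pocket has at most $r/2$ tangent flags.

Perform this operation in all such pockets simultaneously. By Step 2, one round adds at most $8h^3$ edges. After $h$ rounds no tangent flag of $\Phi$ remains.
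\end{proof}

\subsection{Bundles}

Let $t$ be a sufficiently large integer, and put
\[
m=\lceil C_0\log^4t\rceil,\qquad \delta=C_1m^3t^{-2/3},
\]
where $C_0$ and $C_1$ are sufficiently large absolute constants.

Consider a frame with at most $m$ edges. Its inner polygon $S$ has at most $2m$ vertices, which we list counterclockwise from the leftmost one. The \emph{shape} of the frame records the number of vertices, the position of the rightmost one, and which edges of $S$ are frame edges. There are $2^{O(m)}$ shapes. The \emph{lines of the frame} are the lines spanned by the edges of $S$. They are non-vertical and include the lines bounding $O$.

Fix an orientation of every line in the plane. The \emph{type} of a flag $(y,\ell)$ with respect to the frame records whether $y$ is above, on, or below each line of the frame, and whether each vertex of $S$ is to the left of, on, or to the right of $\ell$.

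For a given shape, the type determines whether $y\in O$ and whether the flag is tangent. If $y\notin S$ and $\ell$ meets $\inter S$, it also determines on which side of $y$ the segment $\ell\cap S$ lies. Indeed, $\ell$ enters $S$ through the unique edge that leads from a vertex strictly to the left of $\ell$ to a vertex that is not. The point $y$ precedes $S$ exactly when it is on the outer side of the line of that edge.

\begin{definition}
A \emph{bundle} $\B$ is a nonempty subfamily of $\F$ together with a frame of at most $m$ edges for each member, all of the same shape, and a distinguished member called the \emph{leader}. We write $U(\B)$ for the union of the members.

A flag is \emph{critical} for $\B$ if it is tangent to the leader's frame, or if its type is not the same for all members. The bundle \emph{crosses} a triangle if some line of the leader's frame meets the interior of that triangle.
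\end{definition}

The six \emph{flags of a triangle} consist of a vertex and the line of a side through that vertex.

\begin{lemma}\label{lem:triangle}
Suppose that a member $K$ of a bundle $\B$ meets the interior of a triangle $\Delta$. Then $\B$ crosses $\Delta$, or $K$ contains a vertex of $\Delta$, or a flag of $\Delta$ is critical for $\B$.
\end{lemma}

\begin{proof}
Assume that the first and third alternatives fail, and let $S$ and $O$ be the polygons of the frame of $K$. The flags of $\Delta$ have the same types for $K$ as for the leader. So none of them is tangent to the frame of $K$, and no line of this frame meets $\inter\Delta$. It follows that $\Delta\subseteq O$, and that either $\Delta\subseteq S$ or $\Delta\cap\inter S=\emptyset$.

In the former case $K$ contains the vertices of $\Delta$. In the latter case $K$ has points both inside and outside $\Delta$, so it meets a side $e$ of $\Delta$. Suppose that $K$ contains neither endpoint of $e$. By convexity, the line of $e$ then meets $K$ only within $e$, so it misses $\inter S$. The endpoints of $e$ are in $O\setminus S$. Thus a flag of $\Delta$ is tangent, a contradiction.
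\end{proof}

\begin{lemma}\label{lem:bundles}
For every probability measure $\varphi$ on flags there is a set $N$ of $O(t\log^9t)$ points with the following property. The members of $\F$ disjoint from $N$ can be partitioned into $t^{O(m)}$ bundles, for each of which the critical flags have $\varphi$-measure at most $1/t$.
\end{lemma}

\begin{proof}
Tangency to a frame with at most $m$ edges is a fixed Boolean combination of $O(m)$ conditions, each comparing a point with a line. By Theorem~\ref{thm:epsnet}, there is a set $\Phi$ of $O(tm\log m\log t)$ flags that contains a tangent flag of every such frame whose tangent flags have measure at least $1/(2t)$.

Apply Lemma~\ref{lem:flags} to $\Phi$ to obtain $N$. Since $|\Phi|\le t^2$, every member avoiding $N$ has a frame with at most $m$ edges and no tangent flag in $\Phi$. Fix such a frame for each of these members. Its tangent flags have measure less than $1/(2t)$.

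Put $\eta=1/(8mt)$. By Theorem~\ref{thm:cut}, a triangle containing all members can be subdivided into $O(\eta^{-2})$ triangles so that, for each of them, the flags whose lines meet its interior have measure at most $\eta$. Label each vertex of each inner polygon by a triangle containing it and by the relatively open face of that triangle in which it lies. Points with the same label have the same position relative to every line that misses the interior of their triangle.

Label the lines of the frames in the same way in the dual plane, using the standard duality between points and non-vertical lines. Here the subdivision is taken with respect to the duals of the points of the flags.

Group together the members whose frames have the same shape and the same sequence of labels, and choose leaders arbitrarily. Each frame has at most $4m$ labels, so there are $t^{O(m)}$ groups. In each group, the flags of non-constant type have measure at most $4m\eta=1/(2t)$.
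\end{proof}

The next proposition also controls the union of each bundle.

\begin{proposition}\label{prop:union}
Let $\varphi$ be a probability measure on flags and $\nu$ a probability measure on points. There is a set $N$ of $O(t\log^9t)$ points such that the members of $\F$ disjoint from $N$ can be partitioned into $t^{O(m)}$ bundles $\B$, each satisfying
\[
\varphi(\text{flags critical for }\B)\le3/t\qquad\text{and}\qquad\nu(U(\B))\le\delta .
\]
\end{proposition}

\begin{proof}
Replace each atom $z$ of $\nu$ by many generic points that are interior to all members containing $z$, in number roughly proportional to $\nu(z)$. Regularity makes this possible. We obtain a set $X$ in general position, with $|X|\ge t$, such that $\nu(U)\le2|X\cap U|/|X|$ for every union $U$ of members.

Put $s=t^{2/3}$ and apply Theorem~\ref{thm:part} with $k=\lceil|X|/s\rceil$. This gives at most $s$ classes with associated triangles. Let $N_0$ consist of the vertices of these triangles and of $O(t\log t)$ points that meet every triangle containing at least $|X|/t$ points of $X$.

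Define two more measures on flags. The measure $\varphi_1$ is uniform on the flags of the triangles of the partition. To sample from $\varphi_2$, pick $y\in X$ uniformly, pick another point $y'$ of its class uniformly, and take $y$ with the line $yy'$. Apply Lemma~\ref{lem:bundles} to the members avoiding $N_0$ and the measure $(\varphi+\varphi_1+\varphi_2)/3$, and add $N_0$ to the resulting net.

Fix one of the bundles and let $U$ be its union. Its critical flags have measure at most $3/t$ under each of $\varphi,\varphi_1,\varphi_2$. Since $1/(6s)>3/t$, no flag of a triangle of the partition is critical. By Lemma~\ref{lem:triangle}, the bundle crosses the triangle of every class that meets $U$. Hence only $O(m\sqrt s)$ classes meet $U$.

Let $Z$ be the set of points of $X\cap U$ that lie in pockets of the leader. The leader's inner polygon is a union of at most $2m$ triangles avoiding $N_0$, so it contains at most $2m|X|/t$ points of $X$. If a point of $X\cap U$ is outside the leader's outer polygon, then all flags at that point are critical. The bound on $\varphi_2$ shows that there are at most $3|X|/t$ such points. Therefore
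\begin{equation}\label{eq:Z}
|X\cap U|\le|Z|+(2m+3)|X|/t .
\end{equation}

Split $Z$ into $O(m^2\sqrt s)$ groups according to class and pocket. By the Cauchy--Schwarz inequality, there are $\Omega(|Z|^2/(m^2\sqrt s))$ ordered pairs $(y,y')$ in a common group, where $y=y'$ is allowed. We now bound this number from above.

For $y\in Z$, fix a member $K_y\ni y$ of the bundle, and let $T_y\subseteq K_y$ be the convex hull of $y$ and the inner polygon of $K_y$. This is a union of at most $2m$ triangles avoiding $N_0$, so $|T_y\cap X|\le2m|X|/t$.

Let $y\ne y'$ be in a common group and let $\ell$ be the line through them. Suppose that neither $(y,\ell)$ nor $(y',\ell)$ is critical. Then $\ell$ meets the interior of the leader's inner polygon $S$. The segment $yy'$ lies in a pocket and so misses $S$. Thus one of the two points, say $y'$, lies between the other and $\ell\cap S$. The flag $(y',\ell)$ has the same type for $K_y$ as for the leader, so the same holds for the inner polygon of $K_y$. Hence $y'\in T_y$.

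Consequently, every pair in a common group gives a critical flag or satisfies $y'\in T_y$ or $y\in T_{y'}$. Each ordered pair of distinct points in a class is chosen with probability at least $1/(2k|X|)$ in the definition of $\varphi_2$. So at most $12k|X|/t$ pairs are of the first kind. At most $4m|Z||X|/t$ pairs are of the other kinds. Writing $\zeta=|Z|/|X|$, we get
\[
\frac{\zeta^2}{m^2\sqrt s}=O\Bigl(\frac1{st}+\frac{m\zeta}t\Bigr),
\qquad\text{that is,}\qquad
\zeta^2=O\bigl(m^2t^{-4/3}+m^3t^{-2/3}\zeta\bigr).
\]
Thus $\zeta=O(m^3t^{-2/3})$, and \eqref{eq:Z} gives $\nu(U)\le\delta$ when $C_1$ is large enough.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Weak $\eps$-nets and the bounds for large $q$}

\begin{proof}[Proof of Theorem~\ref{thm:nets}]
Let $\nu$ be the uniform measure on a finite multiset $P$. Take the convex hulls of the sub-multisets of size at least $\eps|P|$, and enlarge them to a regular family $\F$ with the same transversal number. Choose $t=O(\eps^{-3/2}\log^{18}(2/\eps))$ so that $\delta<\eps$, and apply Proposition~\ref{prop:union} with any $\varphi$. Every member has measure at least $\eps$, so no member belongs to a bundle. Hence $N$ is a transversal, and $\tau(\F)=O(t\log^9t)$.
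\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
By \cite[Section 2.2]{KST}, for $q\ge\log p$ we have $\HD_2(p,q)\le p-q+f_2(\beta)+O(1)$ with $\beta=\Omega\bigl(q/(p\log(2p/q))\bigr)$. Theorem~\ref{thm:nets} now gives (b).

Keller \cite[Section 3]{KellerExact} proved that a bound $f_d(\eps)=O(\eps^{-\sigma}\log^k(2/\eps))$ with $\sigma>1$ implies $\HD_d(p,q)=p-q+1$ for all large $p$ and all $q\ge Cp^{1-1/\sigma}\log^{1+k/\sigma}p$, where $C$ is a constant. Taking $\sigma=3/2$ and $k=27$ gives (c).
\end{proof}

\subsection{A random bundle}

We say that a set of points \emph{kills} a bundle if it meets every member of the bundle.

\begin{proposition}\label{prop:random}
There is an absolute constant $C_2$ such that, if $\tau(\F)>C_2t\log^9t$, then some random bundle $\B$ has the following properties:
\begin{enumerate}
\item[(1)] each flag is critical for $\B$ with probability at most $3/t$;
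\item[(2)] each point lies in $U(\B)$ with probability at most $\delta$;
\item[(3)] each set of at most $t$ points kills $\B$ with probability at most $1/10$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a zero-sum game. One player picks a bundle, and the other picks a flag, a point, or a set of at most $t$ points. The first player pays $t/3$ if the flag is critical, $1/\delta$ if the point lies in the union, and $10$ if the set kills the bundle. Otherwise nothing is paid. There are finitely many bundles, and hence finitely many inequivalent moves for the second player. We must show that the value of the game is at most $1$.

By the minimax theorem, it is enough to prove the following. Given probability measures $\varphi$ on flags, $\nu$ on points, and $\psi$ on sets of at most $t$ points, there is one bundle whose expected payment is at most $1$ against each of the three.

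Apply Proposition~\ref{prop:union} to $\varphi$ and $\nu$. It gives a set $N$ and $M=t^{O(m)}$ bundles, all of which are good against $\varphi$ and $\nu$. Call one of these bundles \emph{weak} if a $\psi$-random set kills it with probability more than $1/10$. Take $b=O(m\log t)$ with $(9/10)^bM<1$, and draw $b$ sets independently from $\psi$. With positive probability, every weak bundle is killed by one of them. Fix such a choice.

These sets and $N$ together have $O(t\log^9t)$ points, so some $K\in\F$ avoids all of them. As $K$ avoids $N$, it belongs to one of the bundles. That bundle is not killed by any of the $b$ sets, so it is not weak.
\end{proof}

\subsection{Improved bound on $\HD_2(p,q)$ for fixed $q$}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix $q\ge3$. Implicit constants may now depend on $q$, and we may assume that $p$ is large. Put
\[
n=2qp,\qquad t=\Bigl\lceil n^{\frac{3(q-1)}{2q-3}}\log^{18}n\Bigr\rceil,\qquad
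\Lambda=\frac{n^{q-1}m^3\delta^{q-3}}{t}.
\]
Since $m=O(\log^4n)$, we have
\begin{equation}\label{eq:Lambda}
\Lambda=O\bigl(n^{q-1}m^{3(q-2)}t^{-(2q-3)/3}\bigr)=O(\log^{-6}n).
\end{equation}
Suppose that $\tau(\F)>C_2t\log^9t$. We will find $p$ members of $\F$ no $q$ of which meet. This proves (a), with the factor $\log^{27}p$.

\medskip\noindent\textbf{Step 1: A hierarchy of triangles.}
Let $\B$ be the random bundle of Proposition~\ref{prop:random}. Give each line a weight equal to the probability that it is a line of the leader's frame. The total weight is at most $2m$. Apply Theorem~\ref{thm:cut} with $k=\lceil\log_\lambda t\rceil$ and a triangle $\Delta_0$ that contains all members in its interior.

Let $\alpha(\Delta)$ be the probability that $\B$ crosses $\Delta$, so that $\alpha(\Delta)\le2m\lambda^{-j}$ for $\Delta\in\Xi_j$. Writing $\Delta^+$ for the parent of $\Delta$, we obtain
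\begin{equation}\label{eq:sums}
\sum_{j=1}^k\sum_{\Delta\in\Xi_j}\alpha(\Delta^+)^2=O(m^2k)=O(m^3),
\qquad
\sum_{\Delta\in\Xi_k}\alpha(\Delta)^3=O(m^3/t).
\end{equation}
Say that a bundle \emph{touches} $\Delta$ if its union contains a vertex of $\Delta$ or a flag of $\Delta$ is critical for it. By (1) and (2), $\B$ touches a given triangle with probability at most $3\delta+18/t=O(\delta)$.

\medskip\noindent\textbf{Step 2: Choosing the sets.}
Let $\B_1,\dots,\B_n$ be independent copies of $\B$. For each $i$, define a set of points $N_i$ as follows. It contains the vertices of $\Delta\in\Xi_1\cup\dots\cup\Xi_k$ whenever there are $q-1$ distinct indices other than $i$ such that two of the corresponding bundles cross $\Delta^+$ and the remaining $q-3$ touch $\Delta$. By independence and \eqref{eq:sums},
\[
\mathbb E|N_i|=O\bigl(n^{q-1}m^3\delta^{q-3}\bigr)=O(\Lambda t).
\]
So $|N_i|\le t$ with probability $1-o(1)$. The set $N_i$ is independent of $\B_i$. Hence, by (3), it kills $\B_i$ with probability at most $1/10+o(1)$. Whenever it does not, choose a member $K_i\in\B_i$ disjoint from $N_i$.

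\medskip\noindent\textbf{Step 3: Intersecting tuples are rare.}
Call a set of $q$ indices \emph{bad} if their bundles satisfy one of the following conditions:
\begin{enumerate}
\item[(A)] for some $\Delta\in\Xi_k$, three of them cross $\Delta$, and each of the other $q-3$ crosses or touches $\Delta$;
\item[(B)] for some $\Delta\in\Xi_1\cup\dots\cup\Xi_k$, two of them cross $\Delta^+$, another $q-3$ touch $\Delta$, and a flag of $\Delta$ is critical for the last one.
\end{enumerate}
For $\Delta\in\Xi_k$ we have $\alpha(\Delta)\le2m/t=O(\delta)$. So by (1), \eqref{eq:Lambda} and \eqref{eq:sums}, the expected number of bad sets is
\[
O\bigl(n^qm^3\delta^{q-3}/t\bigr)=O(\Lambda n)=o(n).
\]

We claim that if $q$ of the chosen sets $K_i$ have a common point, then their indices form a bad set. By regularity, we can take the common point off the boundaries of all triangles of the hierarchy. Let $\Delta_0\supseteq\Delta_1\supseteq\dots\supseteq\Delta_k$ be the triangles containing it, where $\Delta_j\in\Xi_j$. Each of the $q$ sets meets the interior of each $\Delta_j$. By Lemma~\ref{lem:triangle}, each of the $q$ bundles crosses or touches each $\Delta_j$. Moreover, all of them cross $\Delta_0$.

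\medskip\noindent\emph{Case 1: At least three of the bundles cross $\Delta_k$.} Then (A) holds.

\medskip\noindent\emph{Case 2: At most two of the bundles cross $\Delta_k$.} Let $\Delta$ be the first triangle in the chain that is crossed by at most two of them. At least three cross $\Delta^+$, and a bundle that crosses $\Delta$ also crosses $\Delta^+$. So we can select two bundles that cross $\Delta^+$ and that include all those crossing $\Delta$. The other $q-2$ bundles do not cross $\Delta$, and therefore touch it.

Let $\B_i$ be one of these $q-2$ bundles. The remaining $q-1$ bundles show that the vertices of $\Delta$ belong to $N_i$. Hence $K_i$ contains no vertex of $\Delta$. By Lemma~\ref{lem:triangle}, a flag of $\Delta$ is critical for $\B_i$. Thus (B) holds, and the claim is proved.

\medskip\noindent\textbf{Step 4: Deletion.}
Delete every index $i$ for which no set $K_i$ was chosen, and one index from each bad set. The expected number of deleted indices is at most $(1/10+o(1))n$. So for some outcome at least $n/2=qp$ indices remain, and no $q$ of the corresponding sets $K_i$ have a common point. In particular, no member of $\F$ occurs $q$ times among them. They therefore include $p$ distinct members of $\F$, no $q$ of which meet.
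\end{proof}

\section{Discussion}\label{sec:discussion}

For $q=3$, Theorem~\ref{thm:main}(a) leaves only the power of the logarithm undetermined. It also improves the $(p,2)$-theorem of~\cite{KST}. That theorem concerns planar families of compact convex sets with the $(p,2)$-property in which every $k$ members have union complexity less than $\binom k2$. Such families are shown there to have the $(kp^4,3)$-property, so the bound $O(k^4p^{16})$ on their transversal number becomes $\tilde O(k^2p^8)$.

For fixed $q\ge4$ we do not determine the exponent. It lies between $\frac{q-1}{q-2}$ and $\frac{3(q-1)}{2q-3}$. Since $\HD_2(p,q)\ge f_2(q/p)$ (see~\cite{KST}), an upper bound with exponent below $3/2$ for any fixed $q$ would improve the exponent for weak $\eps$-nets. The case $q=4$ is thus a natural next target: the lower bound has exponent exactly $3/2$, while ours is $9/5$.

We obtain no improvement for $d\ge3$, and whether $\HD_d(p,d+1)=\tilde O(p^d)$ remains open there. Our argument relies on the fact that a convex set which enters a triangle without containing a vertex, and without being detected by the lines of its frame, produces a tangent flag. In $\R^3$, a thin tip of a convex set can cross an edge of a cell transversally, and we know of no substitute for Lemma~\ref{lem:flags} that controls such crossings. Some difference from the plane should be expected, since Bhore, Browne and Zheng~\cite{BBZ} proved polynomially superlinear lower bounds on $f_d(\eps)$ for all $d\ge3$, and no such bound is known for $d=2$.

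\end{document}
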